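\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{con}[thm]{Conjecture}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\tot}{\mathrm{tot}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[A counterexample to Percival's conjecture]{A Counterexample to Percival's Conjecture for Metrics of Any Finite Smoothness}
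\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Percival's conjecture predicts that when a geodesic flow has one ergodic region and one completely integrable region, almost every Laplace--Beltrami eigenfunction lives in just one of the two. We show that this is false for metrics of class $C^k$, however large $k$ is. In every dimension $d\geq C_0k^2$ we construct a closed manifold with a $C^k$ metric whose phase space splits in this way, and on which every orthonormal eigenbasis has a subsequence of positive upper density that keeps a fixed amount of semiclassical mass in both regions.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Stationary quantum states of high energy are expected to reflect the way in which classical motion explores phase space. We examine this expectation for a free particle on a closed Riemannian manifold $(M,g)$ of dimension $d$.

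The classical system is the geodesic flow $\phi_t$ on $S^*M$, which preserves the Liouville probability measure $\mu_L$. The flow is \emph{ergodic} on an invariant set $U$ if every invariant subset of $U$ is null or has full measure in $U$. We call it \emph{completely integrable} on an open invariant set $R$ if, away from a closed null set, the cone over $R$ carries $d$ independent Poisson commuting constants of motion whose joint level sets are unions of Lagrangian tori.

The quantum system is described by an orthonormal basis $(u_j)$ of $L^2(M)$ with $-\Delta_gu_j=E_ju_j$ and $E_1\leq E_2\leq\dots$. A probability measure $\mu$ on $S^*M$ is a \emph{semiclassical measure} associated to $\mathcal N\subset\N$ if, along some sequence $j\to\infty$ in $\mathcal N$,
\begin{equation}
\langle a(x,E_j^{-1/2}D)u_j,u_j\rangle\to\int_{S^*M}a\,d\mu\qquad\text{for all }a\in C_c^\infty(T^*M).
\end{equation}
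We use the semiclassical calculus of \cite{zworski} throughout. If the flow is ergodic on all of $S^*M$, then $\mu_L$ is the only semiclassical measure associated to a suitable set of density one \cite{shnirelman,zelditch,cdv}.

For systems in which regular and chaotic motion coexist, Percival \cite{percival} proposed in 1973 that the spectrum divides into a regular and an irregular part. Gomes \cite{gomes} gave the proposal the following form.

\begin{con}[Percival's conjecture]\label{percival}
Suppose that phase space is, up to a null set, the disjoint union of invariant sets $U$ and $R$, and that the flow is ergodic on $U$ and completely integrable on $R$. Then there are sets $\mathcal N_U,\mathcal N_R\subset\N$ such that
\begin{enumerate}
\item $\mathcal N_U\cup\mathcal N_R$ has density one;
\item the eigenfunctions indexed by $\mathcal N_U$ equidistribute in $U$;
\item the semiclassical measures associated to $\mathcal N_R$ give no mass to $U$;
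\item $\mathcal N_U$ has density $\mu_L(U)$.
\end{enumerate}
\end{con}

There is a good deal of evidence in its favour. Galkowski \cite{galkowski} showed that along a set of density one, semiclassical measures restrict to multiples of $\mu_L$ on $U$; see also Rivi\`ere \cite{riviere}. Marklof and O'Keefe \cite{marklof} established the analogous splitting for certain quantum maps. Barnett and Betcke \cite{barnett} observed it numerically in Bunimovich's mushroom billiard, and Gomes \cite{gomes} proved it there for almost every length of the stalk, using the eigenvalue variation method of Hassell \cite{hassell}. Partial results for KAM systems were obtained in \cite{gomeskam,gomeshassell}.

On the other side, physicists have found numerically that chaotic states \emph{flood} a regular island when the time needed to escape from the island is shorter than the Heisenberg time, the reciprocal of the mean level spacing \cite{hufnagel,bkm}. In those studies the Heisenberg time is made long by enlarging the system. Two rigorous results are related. Gutkin \cite{gutkin} gave billiards whose eigenfunctions are shared between two invariant sets, but these sets are exchanged by time reversal. Chatterjee and Galkowski \cite{chatterjeegalkowski} forced equidistribution by a nonlocal perturbation of the Laplacian. As far as we know, flooding has not been proved for the Laplacian of any fixed compact manifold. This is what we do here.

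\begin{thm}\label{main}
There is an absolute constant $C_0$ such that for all integers $k\geq3$ and $d\geq C_0k^2$ there is a closed connected $d$-manifold $M$ with a Riemannian metric of class $C^k$ having the following properties.
\begin{enumerate}
\item Up to a null set, $S^*M$ is the disjoint union of two nonempty open invariant sets $U$ and $R$. The geodesic flow is ergodic on $U$ and completely integrable on $R$.
\item There are compact sets $K_U\subset U$ and $K_R\subset R$ and a constant $c>0$ such that, for every orthonormal eigenbasis of $\Delta_g$, some set $\mathcal N\subset\N$ of upper density at least $c$ has
\[
\mu(K_U)\geq c\quad\text{and}\quad\mu(K_R)\geq c
\]
for every semiclassical measure $\mu$ associated to $\mathcal N$.
\end{enumerate}
In particular, Conjecture \ref{percival} fails for every choice of eigenbasis.
\end{thm}

The examples form a residual subset of a ball in a Banach space of conformal factors. The theorem leaves open the case of $C^\infty$ metrics, with or without the piecewise smooth boundary allowed in \cite{gomes}, and the case of low dimension. Finite smoothness and high dimension both belong to the mechanism. At wavelength $h$, a finite-order singularity makes the escape time from $R$ a power of $h^{-1}$ depending only on $k$, whereas the Heisenberg time is $h^{1-d}$. We also point out that the tori from which we prove escape carry one resonance.

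The proof rests on a simple observation. If almost every eigenfunction lived in only one region, then the quantum evolution could not move a positive proportion of the states from $R$ to $U$ on any time scale. It is therefore enough to establish transport at one time, which we take to be of order $h^{-Ck}$. This is far beyond the reach of Egorov's theorem, and we use a random perturbation of the metric in its place.

In Section \ref{sec:flow} we build the manifold. The integrable region lies over a bulb, as in Donnay's surfaces \cite{donnay}, joined by two necks to negatively curved pieces. The bulb carries a tilted Zoll deformation with a weak singularity along a hypersurface. This deformation does not change where geodesics leave the bulb.

In Section \ref{sec:pert} we add a random conformal factor in the ergodic part. It consists of a lattice of weak scatterers and of screens which give random phases to the waves crossing them.

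In Section \ref{sec:bulb} we show that the singularity reflects a little of each wave in an open part of $R$ into $U$. Weak reflection at conormal singularities is well known \cite{berry,gannot}; what we need is a polynomial lower bound for it. We also show that the spectrum of the bulb is evenly spread on very fine scales.

In Section \ref{sec:law} we prove that a wave which has crossed a screen does not refocus, whatever happens to it afterwards. The argument combines analyticity in the random parameters, as in spectral averaging \cite{wegner}, with a resampling argument in the spirit of \cite{chatterjee}. It is the main place where $d$ has to be large.

In Section \ref{sec:transport} we derive a transport equation for the second moments of the resolvent. This is a version of the $T$-equation for random band matrices and the Anderson model \cite{ekyy,bdh}. A Poincar\'e inequality then shows that waves which have left $R$ do not return at once. Section \ref{sec:main} deduces Theorem \ref{main} from Baire's theorem, and the appendix contains a lattice point estimate.

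\section{A Mixed Geodesic Flow}\label{sec:flow}

We may assume that $k$ is odd. We write $d=n+2$.

\subsection*{The bulb}
On the unit sphere, with latitude $\varphi$ and longitude $\vartheta$, consider the $C^k$ metric
\begin{equation}\label{zoll}
(1+\zeta(\varphi))^2d\varphi^2+\cos^2\varphi\,d\vartheta^2 .
\end{equation}
Here $\zeta$ is odd, uniformly small, supported in $|\varphi|<\pi/8$, smooth away from $0$, and equal to $\varphi|\varphi|^k$ near $0$. Between a northernmost point of a geodesic and the next southernmost point, the length and the change in longitude are integrals of $1+\zeta$ against even functions. They are therefore the same as for $\zeta=0$, and \eqref{zoll} is a Zoll metric \cite[Chapter 4]{besse}. To each oriented geodesic we associate the great circle tangent to it at its northernmost point. The two curves coincide in both polar caps $|\varphi|\geq\pi/8$.

Let $p_\pm$ be antipodal points at latitudes $\pm\pi/4$, and let $\ell\in[-1,1]$ be the angular momentum of the associated great circle about the axis through $p_\pm$. In polar coordinates about each of $p_\pm$, replace the round disc of radius $1/4$ by the annulus
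\[
dt^2+f(t)^2d\theta^2,\qquad 0\leq t\leq1/4,
\]
where $f=\sin t$ near $1/4$, $f'>0$ for $t>0$, and $f=f_0(1+t^2)$ near $0$. The small constant $f_0>0$ is fixed below. We obtain a surface $S$ with two geodesic boundary circles. By Clairaut's relation, $\ell$ extends to a constant of motion on $S^*S$. Geodesics with $|\ell|>f_0$ never reach $\partial S$. Those with $|\ell|<f_0$ run from one boundary circle to the other, and the angle about the axis changes by
\begin{equation}\label{twist}
\Theta(\ell)=2\int_0^{\pi/2}\frac{\ell\,dt}{f\sqrt{f^2-\ell^2}},\qquad\text{with } f=\sin t\text{ for }t\geq1/4,
\end{equation}
exactly as if $\zeta=0$. Note that $\Theta'>0$.

For $\alpha\in[1,2]^n$, give $\T^n=(\R/2\pi\Z)^n$ the metric $g_T=f_0^2\sum\alpha_i^{-1}dy_i^2$, whose eigenvalues are
\[
q(m)=f_0^{-2}\sum\alpha_im_i^2,\qquad m\in\Z^n.
\]
The \emph{bulb} is the product $\mathcal B=S\times\T^n$. Its metric is smooth except along the hypersurface $\mathcal E=\{\varphi=0\}$. Let $R$ be the set of unit covectors over $\mathcal B$ whose component in $T^*S$ is nonzero and has direction satisfying $|\ell|>f_0$.

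\subsection*{The necks}
To each boundary component of $\mathcal B$ attach a neck
\begin{equation}\label{neck}
dr^2+f_0^2F_1(r)^2d\theta^2+F_2(r)^2g_T,\qquad0\leq r\leq10.
\end{equation}
The functions $F_i$ are convex and nondecreasing, with $F_1=1+r^2$ and $F_2=1$ near $0$, and $F_1=F_2=e^{r-1}$ for $r\geq2$. The curvature is nonpositive, and equals $-1$ for $r\geq2$.

Take a connected noncompact hyperbolic $d$-manifold $N$ of finite volume whose cusp cross-sections are all tori; see for instance \cite{mrs}. Choose a smooth path of flat metrics $g^s$, $0\leq s\leq1$, constant near its ends, from $d\theta^2+\sum\alpha_i^{-1}dy_i^2$ to a cross-section of one cusp. Continue each neck by
\[
dr^2+f_0^2e^{2r-2}g^{(r-10)/T_0},\qquad10\leq r\leq10+T_0 .
\]
For $T_0$ large the curvature is at most $-1/2$, uniformly in $f_0$ and $\alpha$. For $f_0$ small, the last torus is a cross-section of the cusp. We glue a copy of $N$, truncated there, to each neck. Every remaining cusp is joined to its copy by an auxiliary neck $dr^2+F(r)^2g_{\rm flat}$, where $F$ is even, $F''>0$, and $F$ is a multiple of $e^{|r|}$ for $|r|\geq1$. This defines $M$. We now fix $\alpha$ as in Lemma \ref{lattice}.

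\subsection*{The flat cores}
Take the geodesic of \eqref{zoll} whose northernmost point is $p_+$, and follow it south to $p_-$. Together with a point of $\T^n$ it determines a geodesic $\gamma$ of $M$ with $\ell=0$, which crosses $\mathcal E$ once and runs radially through both necks. The following property of $\gamma$ is the reason for tilting the axis:
\begin{equation}\label{mirror}
\text{the reflection in $\mathcal E$ of the covector at which $\gamma$ crosses $\mathcal E$ lies in $R$.}
\end{equation}
Indeed, for $\zeta=0$ the reflected great circle lies in the plane orthogonal to the axis through $p_\pm$, so $|\ell|=1$. For $\sup|\zeta|$ small we still have $|\ell|>1/2>f_0$.

Let $\mathcal O_\pm$ be small hyperbolic balls centred at the two points of $\gamma$ with $r=8$. In the polar form of their metric, replace the warping function $\sinh s$ by a convex smoothing of $\max(s+s_0,\sinh s)$, $s\geq-s_0$, with $s_0>0$ so small that nothing changes in the outer half of the ball. The curvature stays nonpositive, and each ball acquires a flat core. Call the resulting metric $g_0$. In each core take Euclidean coordinates on a cube $(-2\varrho_1,2\varrho_1)^d$ in which $\gamma$ is the $x_1$-axis.

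Let $\mathcal Z\subset M$ consist of the layers $\{5<r<6\}$ in the two necks \eqref{neck} and the halves $\{x_1>0\}$ of the two cubes. Let $\mathcal X$ be a small open ball about $0$ in the closure of $C_c^\infty(\mathcal Z;\R)$ in $C^k(M)$. Our examples will be metrics $(1+w)g_0$ with $w\in\mathcal X$.

To prove ergodicity we use the criterion of Katok and Burns. For a Jacobi field $J$ orthogonal to a geodesic, write $\mathcal Q(t)=\langle J(t),J'(t)\rangle$. The next statement is their theorem on flows with an eventually uniform infinitesimal Lyapunov function, for the function $\operatorname{sgn}(\mathcal Q)|\mathcal Q|^{1/2}$.

\begin{thm}[{\cite{katokburns}}]\label{kb}
Let $M$ be closed with a $C^3$ metric and let $\mathcal U\subset S^*M$ be open. Suppose that
\begin{enumerate}
\item $\mathcal Q(t_2)\geq\mathcal Q(t_1)$ whenever $t_1\leq t_2$ and the orbit is in $\mathcal U$ at both times;
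\item for some $c>0$, almost every orbit starting in $\mathcal U$ is in $\mathcal U$ at times $t_-<0<t_+$ such that $\pm(\mathcal Q(t_\pm)-\mathcal Q(0))\geq c(|J(0)|^2+|J'(0)|^2)$ for all $J$.
\end{enumerate}
Then the flow is ergodic on each connected component of $\bigcup_t\phi_t(\mathcal U)$.
\end{thm}

Let $M'$ be obtained from $M$ by removing $\mathcal B$, the parts $r\leq3$ of the two necks, the closed balls $\overline{\mathcal O}_\pm$, and the parts $|r|\leq2$ of the auxiliary necks. It has two components.

\begin{prop}\label{classical}
If $\mathcal X$ is small enough, then for every $w\in\mathcal X$ the metric $(1+w)g_0$ satisfies part (1) of Theorem \ref{main}, with $U=\bigcup_t\phi_t(S^*M')$.
\end{prop}

\begin{proof}
On $R$, the energy of the motion in $S$, the function $\ell$ and the $n$ momenta of $\T^n$ are commuting constants of motion. Away from $|\ell|=1$ and $|\ell|=1/\sqrt2$, the value taken on the equator, they are differentiable and independent and their level sets are compact. So the flow is completely integrable on $R$.

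Every geodesic leaves $\overline{\mathcal O}_\pm$, and $|r|$ is convex along geodesics in the removed parts of the necks. An orbit outside $U\cup R$ therefore either stays in a neck with $r$ constant, or stays in $\mathcal B$ with $|\ell|=f_0$ or with no motion in $S$. These orbits form a null set. The set $U$ is connected because $\gamma$ joins the two components of $M'$.

It remains to check the hypotheses of Theorem \ref{kb} for $\mathcal U=S^*M'$. A geodesic segment with endpoints in $M'$ consists of pieces of three kinds.

On a piece in nonpositive curvature, $\mathcal Q'\geq|J'|^2\geq0$. Here we use that the layers $\{5<r<6\}$ remain negatively curved.

A complete crossing of $\mathcal O_\pm$ that meets the inner half has bounded length, and begins and ends with a hyperbolic stretch of definite length. For $w=0$ it increases $\mathcal Q$ by at least $c(|J|^2+|J'|^2)$, measured at either end. This persists for small $w$.

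On a complete crossing of $\mathcal B$, the field $J$ is the orthogonal sum of a field that is affine in $t$, whose contribution to $\mathcal Q$ is nondecreasing, and a Jacobi field of $S$ normal to the projected geodesic. On the geodesic boundary $\partial S$ the second field contributes $\delta\theta\,\delta\ell$ times the speed in $S$, where $(\delta\theta,\delta\ell)$ is the corresponding variation of the angle and of $\ell$. By \eqref{twist}, the crossing increases $\delta\theta\,\delta\ell$ by $\Theta'(\ell)(\delta\ell)^2\geq0$.

This proves hypothesis (1). Hypothesis (2) follows from the same decomposition and Poincar\'e recurrence, since the curvature is at most $-1/4$ near $\overline{M'}$.
\end{proof}

\section{The Random Perturbation}\label{sec:pert}

Until the proof of Theorem \ref{main} we fix $w_0\in\mathcal X\cap C_c^\infty(\mathcal Z)$ and put $g=(1+w_0)g_0$. The parameter $h$ tends to $0$ through powers of $1/2$, and $E$ ranges over $I=[1/2,2]$. Constants $c,C$ do not depend on $h$, $E$ or the random variables. Constants written $c_*,C_*$ are in addition independent of $w_0$ and of the number $\varrho$ below, once $h$ is small enough. We set
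\begin{equation}\label{params}
\delta=\frac1{k+10},\qquad L=h^{-4k-19},\qquad\sigma=h^{C_1k},\qquad\eta=\frac{\sigma^2h^2}{L}.
\end{equation}

We write $X\preceq Y$, or $X=O_\preceq(Y)$, if $\|X\|\leq Ch^{-C_2k}Y$ with an absolute constant $C_2$ that depends neither on $C_1$ nor on $d$. Thus $\eta\preceq\sigma^2\preceq\eta$. Only finitely many such constants $C_2$ occur. We can therefore fix the absolute constant $C_1$ so large that every quantity shown below to be $O_\preceq(\sigma)$ is $O(L^{-10})$. We then choose $C_0$ so that $d\geq C_0k^2$ implies
\begin{equation}\label{dimension}
h^{\delta d/2}\leq\eta^8 .
\end{equation}
In particular $\eta\geq h^{n/4}$.

Choose $\varrho>0$ much smaller than $\varrho_1$ and such that $w_0$ vanishes for $r\leq5+5\varrho$ in the necks and for $x_1\leq12\varrho$ in the cubes. In the two cubes take the boxes
\[
\Omega_\pm=[6\varrho,7\varrho]\times[-\varrho_1,\varrho_1]^{d-1},\qquad\Omega=\Omega_+\cup\Omega_-,
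\]
and let $\Omega'$ be the union of the concentric boxes of half the size. Define $\mathsf d=\dist(\cdot,\Omega)$ near $\Omega$, and $\mathsf d=r-5$ near the two tori $\{r=5\}$.

\subsection*{Screens}
The set $\mathcal S=\{2\varrho\leq\mathsf d\leq3\varrho\}$ has four components. Two enclose the boxes, and the other two together enclose the bulb. Let $(z_l)$ be a maximal $h^\delta$-separated subset of $\mathcal S$, and put $\chi_l=\chi(\dist(\cdot,z_l)/h^\delta)$. Here $\chi=\exp(1-1/\chi_0)$, where $0\leq\chi_0\leq1$ is smooth, equals $1$ on $[0,2]$ and vanishes on $[3,\infty)$. This choice gives $|\chi'|+|\chi''|\leq C_\varepsilon\chi^{1-\varepsilon}$ for every $\varepsilon>0$. Let
\[
w_\omega=h^{1-2\delta}\sum_l\omega_l\chi_l,
\]
where the $\omega_l$ are independent standard Gaussians conditioned on $|\omega_l|\leq h^{-\delta}$.

\subsection*{Scatterers}
Let $x_a$ run over the points of $(3h/100)\Z^d$ for which the ball $\mathcal C_a=B(x_a,h/100)$ lies in $\Omega$. We write $\|u\|_a=\|u\|_{L^2(\mathcal C_a)}$, and $1_a$ for the indicator function of $B(x_a,h/200)$. Fix a real $\beta_0\in C_c^\infty(\R^d)$ with integral $1$ whose moments of orders $1,\dots,\lceil C_1kd\rceil$ vanish. Let
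\[
w_\epsilon=\sigma\sum_a\epsilon_a\beta_a,\qquad\beta_a(x)=\beta_0\big((x-x_a)/h^{1+1/d}\big),
\]
where the $\epsilon_a=\pm1$ are fair signs, independent of each other and of $\omega$.

Both $w_\omega$ and $w_\epsilon$ lie in $C_c^\infty(\mathcal Z)$ and tend to $0$ in $C^k$, uniformly in the random variables. The supports of $w_0$, $w_\omega$ and $w_\epsilon$ are disjoint.

\subsection*{The operators}
With $\nu=(d-2)/4$, a conformal change acts by
\begin{equation}\label{conformal}
\begin{gathered}
(1+w)^{\nu+1}\big(-h^2\Delta_{(1+w)g}-E\big)(1+w)^{-\nu}=-h^2\Delta_g-E+\mathsf V(w),\\
\mathsf V(w)=h^2(1+w)^{-\nu}\Delta_g\big((1+w)^\nu\big)-Ew .
\end{gathered}
\end{equation}
Put $P=P_\omega=-h^2\Delta_g-E+\mathsf V(w_\omega)$. We have $\mathsf V(w_\omega)\in h^{1-3\delta}S_\delta$, where $S_\delta$ denotes the functions whose derivatives of order $j$ are $O(h^{-\delta j})$. Since the scatterers are disjoint and $\epsilon_a^2=1$,
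\[
W:=\mathsf V(w_\epsilon)=W_0+W_1,\qquad W_1=\sum_a\epsilon_aV_a,
\]
where $W_0$ and $V_a$ are real and deterministic, $V_a=1_aV_a$, and in the supremum norm
\begin{equation}\label{va}
W_0\preceq\sigma^2,\qquad V_a\preceq\sigma,\qquad V_a=\sigma(\nu h^2\Delta-E)\beta_a+O_\preceq(\sigma^3).
\end{equation}

Near $\Omega$, let $G_\eta$ be the Euclidean resolvent $(-h^2\Delta-E-i\eta)^{-1}$ and let $G_0$ be its outgoing limit at $\eta=0$. We regard the two boxes as lying in different copies of $\R^d$. The following properties of the free resolvent are standard. First,
\begin{equation}\label{free}
\|1_{\mathcal C_a}G_01_{\mathcal C_b}\|\leq C(1+|x_a-x_b|/h)^{-(d-1)/2}.
\end{equation}
Second, after cutting off to a bounded set, $G_\eta=O(h^{-1})$ and $G_\eta-G_0=O(\eta h^{-2})$. Third, for $c\leq|x-y|\leq C$ the kernel of $G_\eta$ is $h^{-(d+1)/2}e^{i\sqrt E|x-y|/h}$ times an amplitude bounded in $C^\infty$.

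We shall compare the two resolvents
\begin{equation}
G=(P+W-i\eta)^{-1},\qquad\Gh=(P+W_0-\Sigma-i\eta)^{-1},\qquad\Sigma=\sum_aV_aG_0V_a .
\end{equation}
The second does not depend on the signs. In it each scatterer is replaced by a weak absorber, as $\Sigma\preceq\sigma^2$ and $\im\Sigma\geq0$. Both resolvents have symmetric kernels and norm at most $\eta^{-1}$. Moreover
\begin{equation}\label{ward0}
\eta\|Gf\|^2\leq\im\langle Gf,f\rangle,\qquad\eta\|G^*f\|^2\leq\im\langle Gf,f\rangle,
\end{equation}
and the same holds for $\Gh$.

\subsection*{Reduction to finite rank}
A scatterer only sees the value and the gradient of a wave at its centre. To express this, write $\im G_0=\mathcal H\mathcal H^*$, where
\[
\mathcal Hv(x)=c(E)h^{-d/2}\int_{S^{d-1}}e^{i\sqrt E\,x\cdot\theta/h}v(\theta)\,d\theta .
\]
Let $\beta\geq0$ be a smooth radial function with integral $1$ and support in $B(0,1/100)$. Let $\Phi_a:\C^{d+1}\to L^2(\mathcal C_a)$ send the standard basis to positive multiples of the functions $h^{-d/2}\beta$ and $h^{-d/2}\partial_j\beta$, evaluated at $(x-x_a)/h$. Then $\mathcal H^*\Phi_a$ sends the standard basis to $e^{-i\sqrt Ex_a\cdot\theta/h}$ times nonzero multiples of $1,\theta_1,\dots,\theta_d$. We choose the positive multiples, which depend only on $E$, so that $\mathcal H^*\Phi_a$ is an isometry. The matrices $\Gamma_{ab}=\Phi_a^*(\im G_0)\Phi_b$ then satisfy
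\begin{equation}\label{gram}
\Gamma_{aa}=1,\qquad\|\Gamma_{ab}-1\|\leq1/2\quad\text{for nearest neighbours }a\sim b .
\end{equation}
Let $\Phi=(\Phi_a)_a$ be the resulting operator from $\bigoplus_a\C^{d+1}$ to $L^2(\Omega)$. Its norm is at most $C_*$.

\begin{lem}\label{rank}
Let $[u]_a=\|Pu\|_a+\sigma\|u\|_a$. There is a real diagonal matrix $\J=\J(E)$, with $\|\J\|+\|\J^{-1}\|\leq C_*$, such that
\begin{equation}\label{rankeq}
\langle V_au,v\rangle=\sigma h\langle\J\Phi_a^*u,\Phi_a^*v\rangle+O_\preceq([u]_a[v]_a).
\end{equation}
Moreover,
\begin{equation}\label{sampling}
\|u\|_{L^2(\Omega')}\leq C\big(\|\Phi^*u\|+\|Pu\|\big)+O(h^\infty)\|u\| .
\end{equation}
\end{lem}

\begin{proof}
Near $\Omega$ we have $P=-h^2\Delta-E$. On $\mathcal C_a$, the function $u$ differs from a solution of $Pu=0$ by $G_0(1_{\mathcal C_a}Pu)$, whose norm there is at most $C\|Pu\|_a$. So for \eqref{rankeq} we may assume that $Pu=Pv=0$ on $\mathcal C_a$. Then $(h\partial)^\alpha u=O(h^{-d/2}\|u\|_a)$ near $x_a$, and similarly for $v$. By \eqref{va}, integration by parts and the moment conditions,
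\[
\langle V_au,v\rangle=\sigma h^{d+1}\big(2\nu\,h\nabla u\cdot h\nabla\bar v-(2\nu+1)Eu\bar v\big)(x_a)+O_\preceq(\sigma^2\|u\|_a\|v\|_a).
\]
By the mean value property of the Helmholtz equation, the components of $\Phi_a^*u$ are nonzero multiples, depending only on $E$, of $h^{d/2}u(x_a)$ and $h^{d/2}h\partial_ju(x_a)$. This proves \eqref{rankeq}.

By ellipticity, on $\Omega$ the function $u$ differs in $L^2$ by at most $C\|Pu\|+O(h^\infty)\|u\|$ from a function $u_1$ on $\R^d$ with $\|u_1\|\leq C\|u\|$ and semiclassical frequencies $|\xi|\leq2$. The first component of $\Phi_a^*u_1$ is a multiple of $h^{d/2}(\hat\beta(hD)u_1)(x_a)$. Take a cutoff $\chi'$ supported in the interior of $\Omega$ and equal to $1$ near $\Omega'$. Up to $O(h^\infty)\|u\|$, the function $\chi'\hat\beta(hD)u_1$ has frequencies $|\xi|\leq3$. By Parseval's formula its $L^2$ norm is then comparable to $h^{d/2}$ times the $\ell^2$ norm of its values on the lattice. Since $\hat\beta\geq1/2$ for $|\xi|\leq3$, this gives \eqref{sampling}.
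\end{proof}

\section{Spectral Theory of the Bulb}\label{sec:bulb}

We first show that waves in a fixed open part of $R$ can be detected in $\Omega$, at a polynomial cost that does not depend on $d$.

\begin{prop}\label{leak}
If $\mathcal X$ is small enough, there is an operator $B=\Op_h(\mathfrak b)$, independent of $w_0$ and $\varrho$, such that for all $E\in I$, all $\omega$ and all $u\in H^2(M)$,
\begin{equation}\label{leakeq}
\|Bu\|\leq Ch^{-k-4}\big(\|Pu\|+\|u\|_{L^2(\Omega')}\big)+O(h^\infty)\|u\| .
\end{equation}
The kernel of $B$ is supported over a compact subset of the interior of $\mathcal B\setminus\mathcal E$. The symbol $\mathfrak b\in C_c^\infty$ is nonzero, does not depend on $h$, and is supported in the cone over $R$ and in $\{0.9<|\xi|^2<1.1\}$.
\end{prop}

\begin{proof}
Let $\mathcal V\subset T^*M|_{\mathcal E}$ be a small conic neighbourhood of the covector at which $\gamma$ crosses $\mathcal E$. If $\mathcal V$ and $\mathcal X$ are small, every geodesic through $\mathcal V$ reaches the interior of $\Omega'$ in both time directions without meeting $\mathcal E$ again. By \eqref{mirror} we may also assume that the reflection of $\mathcal V$ lies in the cone over $R$. These choices do not depend on $w_0$ or $\varrho$.

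Call a quantity \emph{controlled} if its norm is at most $C(h^{-1}\|Pu\|+\|u\|_{L^2(\Omega')})+O(h^\infty)\|u\|$. By propagation of singularities \cite[Appendix E]{dyatlovzworski}, $u$ is microlocally controlled along these geodesics on both sides of $\mathcal E$. The screens do not affect the positive commutator proof. Indeed, $\mathsf V(w_\omega)$ is real, and its commutator with $\Op_h(a)$, $a\in C_c^\infty$, has size $h^{2-4\delta}$ and is microsupported in $\supp a$.

Near $\mathcal E$ the metric is $ds^2+\mathsf f(s)^2d\vartheta^2+g_T$, where $s=\varphi+|\varphi|^{k+2}/(k+2)$ and $\mathsf f=\cos\varphi$. The restrictions of $\mathsf f$ to $\pm s\geq0$ extend to smooth functions $\mathsf f_\pm$, and
\[
\mathsf f_+-\mathsf f_-=\mathsf m(s)+O(s^{k+4}),\qquad\mathsf m(s)=2s^{k+3}/(k+2).
\]
On $\pm s>0$ we have $\mathsf f^{1/2}P\mathsf f^{-1/2}=(hD_s)^2-\mathcal K_\pm$, where $\mathcal K_\pm$ is the Fourier multiplier in $(\vartheta,y)$ with symbol
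\[
E-\xi_\vartheta^2/\mathsf f_\pm^2-q(\xi_y)-h^2(\mathsf f_\pm^{1/2})''/\mathsf f_\pm^{1/2}.
\]
Let $v$ be $\mathsf f^{1/2}u$, localised by a Fourier multiplier to tangential frequencies near those of $\mathcal V\cap\{|\xi|^2=E\}$. There $\mathcal K_\pm\geq c$. Solving order by order in $h$, we find multipliers $\Lambda_\pm=\mathcal K_\pm^{1/2}+O(h)$ with $\Lambda_\pm^2+(hD_s\Lambda_\pm)=\mathcal K_\pm+O(h^\infty)$. Then
\[
(hD_s)^2-\mathcal K_\pm=(hD_s+\Lambda_\pm)(hD_s-\Lambda_\pm)+O(h^\infty).
\]
So $v_\pm=(hD_s-\Lambda_\pm)v$ solves, on $\pm s>0$, a first order equation whose right side has norm at most $C\|Pu\|+O(h^\infty)\|u\|$ and whose characteristics are the southbound geodesics. For $s\neq0$, $v_\pm$ is controlled microlocally near the geodesics through $\mathcal V$, and off the characteristic set it is controlled by ellipticity. The energy estimate for the first order equation shows that both traces $v_\pm|_{s=0}$ are microlocally controlled on the tangential projection of $\mathcal V\cap\{|\xi|^2=E\}$. Since $v$ and $\partial_sv$ are continuous across $\mathcal E$, the same is true of
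\begin{equation}\label{jump}
(v_--v_+)|_{s=0}=(\Lambda_+-\Lambda_-)v|_{s=0}.
\end{equation}

To compute the multiplier in \eqref{jump}, note that
\[
(\Lambda_++\Lambda_-+hD_s)(\Lambda_+-\Lambda_-)=\mathcal K_+-\mathcal K_-+O(h^\infty).
\]
Expand in powers of $s$ and $h$, and observe that $hD_s$ preserves the total degree. The part of lowest degree on the right is $(2\xi_\vartheta^2+\frac12(hD_s)^2)\mathsf m$. Writing $\Lambda_0$ for the value of $\Lambda_\pm$ at $s=h=0$ and inverting $2\Lambda_0+hD_s$ by a geometric series, we find
\[
(\Lambda_+-\Lambda_-)|_{s=0}=\frac{\xi_\vartheta^2+\Lambda_0^2}{\Lambda_0}\Big(\frac{-hD_s}{2\Lambda_0}\Big)^{k+3}\mathsf m+O(h^{k+4}).
\]
This is $h^{k+3}$ times an elliptic symbol. Hence $h^{k+3}v|_{s=0}$ is microlocally controlled, and then so is $h^{k+3}hD_sv|_{s=0}$. The energy estimate for the Cauchy problem in $s$ now controls $h^{k+3}u$ microlocally along the reflected geodesics, for small $s>0$. Take $\mathfrak b$ supported near a unit covector on the reflection of $\gamma$. Together with the elliptic estimate off the energy surface, this gives \eqref{leakeq}.
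\end{proof}

Next we study the spectrum of the bulb when waves leaving it never return. Let $M_\sep$ be $\mathcal B$ with the necks \eqref{neck} continued to $r\in[0,\infty)$, where now $F_1=F_2$ is unchanged on $[2,6]$, nondecreasing, and constant for $r\geq7$. On $M_\sep$ define
\[
G_\sep=(-h^2\Delta-E-i\eta)^{-1},\qquad\rho_\sep(E)=h^d\tr\big(B(\im G_\sep)B^*\big).
\]

\begin{prop}\label{density}
The set $\{E\in I:\rho_\sep(E)\geq c_*\}$ has measure at least $c_*$.
\end{prop}

\begin{proof}
The support condition on $\mathfrak b$ gives $\|(-h^2\Delta-1)B^*\|_\HS\leq\frac15\|B\|_\HS$. By the spectral theorem and Chebyshev's inequality,
\[
\int_I\rho_\sep\,dE\geq\tfrac12h^d\|B\|_\HS^2\geq c_* .
\]
It therefore suffices to prove that $\rho_\sep\leq C_*$.

On functions with $y$-dependence $e^{im\cdot y}$, the operator $-h^2\Delta$ acts as $P_2+tF_2^{-2}$ with $t=h^2q(m)$. Here $P_2$ is a self-adjoint operator in two variables that does not depend on $m$, and we put $F_2=1$ on $S$. For a unit vector $v\in L^2(S)$, the function
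\[
\mathsf h_v(t)=\im\big\langle(P_2+tF_2^{-2}-E-i\eta)^{-1}v,v\big\rangle
\]
is positive and harmonic for $\im t<\eta$, and is at most $C_*/|\im t|$ for $\im t<0$. Hence $\int_\R\mathsf h_v\,dt\leq C_*$. By Harnack's inequality, $\mathsf h_v$ varies by a bounded factor on real intervals of length $\eta$. Lemma \ref{lattice} now gives
\[
\sum_{h^2q(m)\leq2}\mathsf h_v(h^2q(m))\leq C_*h^{-n}.
\]
Let $\Delta_S$ be the Dirichlet Laplacian of $S$. Up to $O(h^\infty)$ in trace norm, we have $B^*B\leq C_*(1-h^2\Delta_S)^{-2}1_{[0,2]}(h^2q(D_y))$ on $L^2(\mathcal B)$. We sum over the eigenfunctions $v$ of $\Delta_S$ and use $\tr(1-h^2\Delta_S)^{-2}\leq C_*h^{-2}$.
\end{proof}

\section{Resolvent Estimates}\label{sec:law}

In this section we show that, as seen from inside a screen, the rest of $M$ can be replaced by an outgoing condition. An event holds with \emph{overwhelming probability} if its complement has probability $O(h^\infty)$, uniformly in $E$.

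We shall move one parameter at a time into the complex plane. Call $\omega$ \emph{admissible} if $|\re\omega_l|\leq h^{-\delta}$ for all $l$, and all coordinates are real except possibly one, say $\omega_l$, with $0\leq\im\omega_l\leq1$. The first term of $\mathsf V(w_\omega)$ in \eqref{conformal} then has imaginary part at most $C_\varepsilon h^{3-4\delta}(\im\omega_l)\chi_l^{1-\varepsilon}$. Since $h\chi_l^{1-\varepsilon}\leq h^{1/2}\chi_l+h^{1/(2\varepsilon)}$, we obtain
\begin{equation}\label{dissip}
\im\mathsf V(w_\omega)\leq-\tfrac14h^{1-2\delta}(\im\omega_l)\chi_l+O(h^\infty).
\end{equation}

A family of functions $s_\omega$, indexed by admissible $\omega$, is called \emph{screened} if it is supported in $\mathcal S$, bounded by a power of $h^{-1}$, holomorphic in each $\omega_l$, and $O(h^\infty)$ on $B(z_l,h^\delta)$ whenever $\im\omega_l=1$.

\begin{lem}\label{wkb}
Let $u^0=e^{i\psi/h}\mathfrak a$ solve $(-h^2\Delta_g-E-i\eta)u^0=0$ on a component of $\{\varrho/2<\mathsf d<5\varrho\}$. Assume that $\psi$ is real, $|d\psi|^2=E$, that $d\psi$ and $\mathfrak a$ are bounded in $C^\infty$, and that $\mathsf d$ increases at a rate at least $c$ along $\nabla\psi$. Then there are functions $u_\omega$, equal to $u^0$ for $\mathsf d\leq\varrho$ and to $0$ for $\mathsf d\geq3\varrho$, such that
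\[
(P_\omega-i\eta)u_\omega=s_\omega+O(h^\infty),
\]
where $s_\omega$ is screened and $|s_\omega|\leq Ch$. The first derivatives of $s_\omega$ in $x$ and $\omega$ are bounded by a power of $h^{-1}$.
\end{lem}

\begin{proof}
Let $\Psi$ solve $2\nabla\psi\cdot\nabla\Psi=-ih^{-1}\mathsf V(w_\omega)$, with $\Psi=0$ for $\mathsf d\leq\varrho$. Then $\Psi\in h^{-3\delta}S_\delta$, and $\re\Psi\leq1$ by \eqref{dissip}. We look for a solution $e^{i\psi/h+\Psi}\tilde{\mathfrak a}$. The equation for the amplitude is
\[
2i\nabla\psi\cdot\nabla\tilde{\mathfrak a}+i(\Delta\psi+\eta/h)\tilde{\mathfrak a}=-he^{-\Psi}\Delta(e^\Psi\tilde{\mathfrak a}).
\]
The right side maps $S_\delta$ to $h^{1-8\delta}S_\delta$, and $8\delta<1$. Starting from $\mathfrak a$ and integrating repeatedly along the rays, we obtain a solution $\tilde{\mathfrak a}\in S_\delta$ modulo $O(h^\infty)$. It equals $\mathfrak a$ for $\mathsf d\leq\varrho$ and is holomorphic in each $\omega_l$. Multiply by a cutoff that drops from $1$ to $0$ inside $\mathcal S$, and let $s_\omega$ be the commutator term. A ray that reaches $B(z_l,h^\delta)$ has travelled a distance at least $h^\delta$ in $\{\chi_l=1\}$. So if $\im\omega_l=1$, then \eqref{dissip} gives $\re\Psi\leq-ch^{-\delta}$ on this ball.
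\end{proof}

In the next lemma the signs are frozen, $\mathcal W$ is either $W$ or $W_0-\Sigma$, and $G_\omega=(P_\omega+\mathcal W-i\eta)^{-1}$. For a screened family, let $s^\sharp(\omega)$ be the supremum of $\|s_{\omega'}\|_{L^\infty}$ over the real admissible $\omega'$ that differ from $\omega$ in at most one coordinate.

\begin{lem}\label{screen}
Let $f,f'$ have norm at most $2$. Suppose that
\[
(P_\omega+\mathcal W-i\eta)u_\omega=f+s_\omega+O_{L^2}(h^\infty)
\]
with $s_\omega$ screened, and that $f$, $f'$ and $\langle u_\omega,f'\rangle$ do not depend on $\omega$. Then for every integer $p\geq1$, the random variable $X=\langle G_\omega f-u_\omega,f'\rangle$ satisfies
\[
(\E|X|^{2p})^{1/p}\leq C_p\,\eta^4\,(\E|s^\sharp|^p)^{1/p}+O(h^\infty).
\]
\end{lem}

\begin{proof}
Partition $\mathcal S$ into sets $\mathcal S_l\subset B(z_l,h^\delta)$. Then
\[
X=\sum_lX_l+O(h^\infty),\qquad X_l=-\langle G_\omega1_{\mathcal S_l}s_\omega,f'\rangle .
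\]
By \eqref{dissip}, $G_\omega$ is holomorphic in $\omega_l$ and has norm at most $2/\eta$ for admissible $\omega$. In the expectation of $X_l$ over $\omega_l$ alone, move the contour to the other three sides of the rectangle $|\re\omega_l|\leq h^{-\delta}$, $0\leq\im\omega_l\leq1$. The Gaussian density is $O(h^\infty)$ on the vertical sides, and $X_l=O(h^\infty)$ on the top. So this conditional expectation is $O(h^\infty)$.

Write $\sup_l$ and $\osc_l$ for the supremum and the oscillation over real $\omega_l$, the other coordinates being fixed. Since $\mathcal S_l$ has volume $O(h^{\delta d})$,
\begin{equation}\label{small}
\textstyle\sup_l|X_l|\leq C\eta^{-1}h^{\delta d/2}s^\sharp\qquad\text{for each }l.
\end{equation}
Changing $\omega_l$ adds a potential $V$ with $|V|\leq1$ supported in $\supp\chi_l$, and then $G_{\omega'}-G_\omega=-G_\omega(V-VG_{\omega'}V)G_\omega$. The supports of the $\chi_l$ have bounded overlap, so
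\begin{equation}\label{influence}
\sum_l\osc_lX\leq C\eta^{-1}\sum_l\|G_\omega f\|_{L^2(\supp\chi_l)}\|G_\omega^*f'\|_{L^2(\supp\chi_l)}\leq C\eta^{-3}.
\end{equation}

Let $X'=|X|^{2p-2}\bar X$, and let $\omega^l$ be $\omega$ with its $l$th coordinate resampled independently. By the first paragraph, $\E[X_l(\omega)X'(\omega^l)]=O(h^\infty)$. Also
\[
|X'(\omega)-X'(\omega^l)|\leq C_p(\osc_lX)\big(|X(\omega)|^{2p-2}+|X(\omega^l)|^{2p-2}\big).
\]
Neither $\sup_l|X_l|$ nor $\osc_lX$ depends on $\omega_l$. Therefore, up to $O(h^\infty)$,
\[
\E|X|^{2p}=\sum_l\E\big[X_l(\omega)(X'(\omega)-X'(\omega^l))\big]\leq C_p\,\E\Big[|X|^{2p-2}\sum_l{\textstyle\sup_l}|X_l|\,\osc_lX\Big].
\]
By \eqref{small}, \eqref{influence} and \eqref{dimension}, the last sum is at most $C\eta^4s^\sharp$. H\"older's inequality finishes the proof.
\end{proof}

\begin{prop}\label{law}
For each $E\in I$, with overwhelming probability we have, for all $a,b$,
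\begin{align}
1_{\mathcal C_a}(G-G_0)1_{\mathcal C_b}&\preceq\sigma,&G1_{\mathcal C_a}&\preceq\sigma^{-1},\label{lawG}\\
\Phi_a^*(\Gh-G_0)\Phi_b&\preceq\sigma,&\eta\|\Gh\Phi_a\|^2&\leq2 .\label{lawGh}
\end{align}
Furthermore,
\begin{equation}\label{lawB}
\E\,\big|h^d\tr(B(\im\Gh)B^*)-\rho_\sep(E)\big|\leq C\eta .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: matrix elements near $\Omega$.} Let $f,f'$ be fixed functions of norm at most $1$, each supported within distance $O(h)$ of a site. Put $\tilde f=f-W_1G_\eta f$. Since the boxes are convex, Lemma \ref{wkb} applies to $h^{(d+1)/2}G_\eta(\cdot,y)$ for each $y\in\supp\tilde f$. Integrating against $\tilde f(y)$, we obtain $u_\omega$, equal to $G_\eta\tilde f$ near $\Omega$, with
\[
(P_\omega+W-i\eta)u_\omega=f_1+s_\omega+O(h^\infty),\qquad f_1=\tilde f+WG_\eta\tilde f=f+O_\preceq(\sigma^2).
\]
Here $s_\omega$ is screened, and is obtained by applying to $\tilde f$ a kernel bounded by $Ch^{-d/2}$. For fixed $x$ and $\omega$ it follows that
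\[
s_\omega(x)=O(1)+\sum_a\epsilon_ac_a,\qquad|c_a|\leq C\|V_aG_\eta f\|,
\]
where the $c_a$ do not depend on the signs and $\sum|c_a|^2\leq C$. We apply Hoeffding's inequality and take a union bound over $l$ and over nets of polynomial size in $x$ and $\omega_l$. This gives $s^\sharp\leq h^{-1}$ with overwhelming probability. By Lemma \ref{screen} and Markov's inequality, $|\langle Gf_1-G_\eta\tilde f,f'\rangle|\leq\sigma$ with overwhelming probability. Hence
\begin{equation}\label{entry}
\langle(G-G_0)f,f'\rangle\preceq\sigma+\sigma^2\|G^*f'\| .
\end{equation}
The right side is $O_\preceq(1)$. Taking $f=f'$ and using \eqref{ward0}, we get $G^*f'\preceq\sigma^{-1}$. So the left side of \eqref{entry} is $O_\preceq(\sigma)$.

The same argument applies to $\Gh$, with $\tilde f=f$. Together with \eqref{ward0} and \eqref{gram}, this proves \eqref{lawGh}.

\emph{Step 2: operator norms.} Let $\tilde G$ be the Euclidean resolvent $(-h^2\Delta+W-E-i\eta)^{-1}$. Near $\Omega$, a Neumann series gives $\tilde G-G_0\preceq\sigma$, and the kernel of $G-\tilde G$ solves the homogeneous equation in each variable. The potential $W$ is smooth on the scale $h^{1+1/d}$. Cut off $G-\tilde G$ smoothly to the cubes of side $h$ about $x_a$ and $x_b$. By elliptic regularity, the result has norm $O(\eta^{-1})$ even after any fixed number of derivatives $h^{1+1/d}\partial$ is applied on either side. Expand it in Fourier series on the two cubes. Frequencies above $h^{-1-2/d}$ contribute $O(h^\infty)$. There remain $O(h^{-2})$ modes on each cube, and each matrix element is $O_\preceq(\sigma)$ by Step 1. This proves the first bound in \eqref{lawG}, and the second follows from \eqref{ward0}.

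\emph{Step 3: the bulb.} Let $f\in L^2(\mathcal B)$ be a unit vector with $y$-dependence $e^{im\cdot y}$. In each neck of $M_\sep$, expand $G_\sep f$ in a Fourier series in $\theta$. Each mode solves an ordinary differential equation in $r$ with a nonincreasing effective potential $V$, and $V(r)=V(4)e^{8-2r}$ on $[2,6]$.

If $V(4)>1/4$, then $V>5$ on $[2,2.5]$. By ellipticity the sum of these modes is $O(h^\infty)$ on $[2.1,2.4]$, and we cut it off there. There are $O(h^{-1})$ other modes. Each has no turning point in $r\geq4$, and is an outgoing exponential for $r\geq7$ because it is square integrable. By the one-dimensional WKB method, it is $O(\eta^{-1})$ times a function $u^0$ as in Lemma \ref{wkb}. We continue it into the screen by that lemma.

We obtain a function $u_\omega$ on $M$ that equals $G_\sep f$ on $\mathcal B$, vanishes near $\Omega$, and satisfies the hypotheses of Lemma \ref{screen} with $s^\sharp\leq C\eta^{-1}$. Thus
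\[
\E|\langle(\Gh-G_\sep)f,f'\rangle|\leq C\eta\|f'\|\qquad\text{for }f'\in L^2(\mathcal B).
\]
Let $f$ run over an orthonormal basis of Dirichlet eigenfunctions of $\mathcal B$ of the above form, and take $f'=B^*Bf$. Since $B(1-h^2\Delta)^j$ is bounded for every $j$, Weyl's law gives $\sum_f\|B^*Bf\|\leq Ch^{-d}$. Summing and taking imaginary parts proves \eqref{lawB}.
\end{proof}

\section{Results on Transport}\label{sec:transport}

We now fix $E$ and $\omega$, and write $\E_\epsilon$ for the expectation over the signs. Call $(E,\omega)$ \emph{good} if \eqref{lawGh} holds and \eqref{lawG} fails with conditional probability at most $h^{10d}$. For each $E$, this happens with probability $1-o(1)$, uniformly in $E$.

For a source $f\in L^2(M)$, define
\[
Tf=\sigma h\,(\J\Phi_a^*\Gh f)_a,\qquad\|f\|_+^2=\|f\|^2+\eta\|\Gh f\|^2 .
\]
The vector $Tf$ lists the amplitudes for the wave emitted by $f$ to be scattered first at the site $a$. The function $u=\Gh f$ satisfies $Pu=f+O_\preceq(\sigma^2\|u\|)$. Hence
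\begin{equation}\label{apriori}
u\preceq\sigma^{-1}\|f\|_+,\qquad Pu\preceq\|f\|_+,\qquad Tf\preceq\|f\|_+,\qquad\sum_a[u]_a^2\preceq\|f\|_+^2 .
\end{equation}

\begin{lem}\label{flux}
For all $f\in L^2(M)$,
\begin{align}
\im\langle\Gh f,f\rangle&=\eta\|\Gh f\|^2+\|Tf\|^2+O_\preceq(\sigma\|f\|_+^2),\label{ward}\\
\eta\|B\Gh f\|^2&\leq Ch^{-2k-8}L^{-1}\|Tf\|^2+O_\preceq(\sigma\|f\|_+^2).\label{obs}
\end{align}
\end{lem}

\begin{proof}
With $u=\Gh f$ we have $\im\langle\Gh f,f\rangle=\eta\|u\|^2+\sum_a\|\mathcal H^*V_au\|^2$. If $v\in L^2(S^{d-1})$ is a unit vector, then $[\mathcal Hv]_a\leq C\sigma$. So \eqref{rankeq} gives
\[
\mathcal H^*V_au=\mathcal H^*\Phi_a(Tf)_a+O_\preceq(\sigma[u]_a).
\]
Since $\mathcal H^*\Phi_a$ is an isometry, \eqref{ward} follows from \eqref{apriori}. For \eqref{obs}, combine \eqref{leakeq}, \eqref{sampling} and \eqref{apriori} with $\eta\|\Phi^*u\|^2\leq CL^{-1}\|Tf\|^2$.
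\end{proof}

Our aim is a lower bound for the nonnegative matrices
\[
Y_a=\eta\,\E_\epsilon\big[\Phi_a^*G^*B^*BG\Phi_a\big],
\]
which measure the share of its lifetime that a wave emitted at $x_a$ spends in the support of $\mathfrak b$. For good $(E,\omega)$ they are bounded, by \eqref{ward0} and \eqref{lawG}. We write $Y$ for the block diagonal operator with blocks $Y_a$. The next proposition says that after a scattering event the wave starts afresh.

\begin{prop}\label{kinetic}
If $(E,\omega)$ is good, then for every $f$ that does not depend on the signs,
\[
\eta\,\E_\epsilon\|BGf\|^2=\eta\|B\Gh f\|^2+\langle YTf,Tf\rangle+O_\preceq(\sigma\|f\|_+^2).
\]
\end{prop}

\begin{proof}
All resolvents below have norm at most $\eta^{-1}\leq h^{-d/4}$. The event on which \eqref{lawG} fails therefore contributes negligibly to each error term, and we assume \eqref{lawG} when estimating them.

Let $u=\Gh f$, and let $G^a$ be $G$ with $\epsilon_a$ replaced by $0$. From $G=\Gh-G(W_1+\Sigma)\Gh$ and $G^a=G+\epsilon_aGV_aG^a$ we obtain the identity
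\begin{equation}\label{expansion}
Gf=u-\sum_a\epsilon_aG^aV_au+G\sum_aV_a(G^a-G_0)V_au .
\end{equation}
Also $G^a1_a=G1_a(1-\epsilon_aV_aG1_a)^{-1}=G1_a(1+O_\preceq(\sigma))$. In particular $1_a(G^a-G_0)1_a\preceq\sigma$. As the $V_a$ have disjoint supports, the last term in \eqref{expansion} is $O_\preceq(\sigma\|u\|)$, and after multiplication by $\eta^{1/2}$ it is $O_\preceq(\sigma\|f\|_+)$. The middle term has mean zero. It thus suffices to prove that
\begin{equation}\label{double}
\eta\sum_{a,b}\E_\epsilon\big[\epsilon_a\epsilon_b\langle BG^aV_au,BG^bV_bu\rangle\big]=\langle YTf,Tf\rangle+O_\preceq(\sigma\|f\|_+^2).
\end{equation}

\emph{Diagonal terms.} For a unit vector $v'$, the function $v=G^*B^*v'$ solves $(P+W+i\eta)v=0$ near $\Omega$. So $[v]_a\preceq\sigma\|v\|_a\preceq1$. By \eqref{rankeq} and the formula for $G^a1_a$,
\[
BG^aV_au=BG\Phi_a(Tf)_a+O_\preceq([u]_a).
\]
In view of \eqref{apriori}, the terms with $a=b$ add up to the right side of \eqref{double}.

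\emph{Off-diagonal terms.} Put $g_{ab}=\|1_aG1_b\|$ and $m_{ab}=\|1_aG^*B^*BG1_b\|$. Both are symmetric in $a,b$, and $m_{aa}\preceq\sigma^{-2}$. A solution of $(h^2\Delta+O(1))v=0$ in $\mathcal C_a$ is bounded by $Ch^{-d/2}\|v\|_a$ on the half ball. So if an operator $A$ takes values in such solutions, then $\|1_aA\|_\HS\leq C\|1_{\mathcal C_a}A\|$. Applying this to $G1_{M\setminus\mathcal C_a}$ and to $G^*B^*BG$ gives
\[
\sum_{b\neq a}g_{ab}^2\preceq\sigma^{-2},\qquad\sum_bm_{ab}^2\preceq\sigma^{-6}.
\]
By \eqref{lawG}, each $g_{ab}$ is either $O_\preceq(\sigma)$ or at most twice the right side of \eqref{free}. Since $2(d-1)>d$, it follows that $\sum_{b\neq a}g_{ab}^4\preceq1$. Therefore
\begin{equation}\label{schur}
\sum_{b\neq a}g_{ab}^2\,(m_{ab}+\sigma^{-1}g_{ab})\preceq\sigma^{-3}.
\end{equation}

Fix $a\neq b$. Let $G^a_\pm$ be $G^a$ with $\epsilon_b=\pm1$, and let $G^b_\pm$ be $G^b$ with $\epsilon_a=\pm1$. The average of $\epsilon_bG^a$ over $\epsilon_b$ is $-G^a_+V_bG^a_-$. The $(a,b)$ term of the sum in \eqref{double} therefore equals
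\begin{equation}\label{cross}
\E_\epsilon\big\langle BG^a_+V_bG^a_-V_au,\ BG^b_+V_aG^b_-V_bu\big\rangle .
\end{equation}
Each of these four resolvents $G'$ is obtained from $G$ by adding a potential $V'\preceq\sigma$ on the two half balls. With $1_{ab}=1_a+1_b$, we have
\[
G'1_{ab}=G1_{ab}(1+V'G1_{ab})^{-1}.
\]
As a $2\times2$ block matrix, the last factor has bounded diagonal blocks and off-diagonal blocks $O_\preceq(\sigma g_{ab})$. For any two such resolvents it follows that
\[
1_aG'1_b\preceq g_{ab},\qquad1_a(G')^*B^*BG''1_b\preceq m_{ab}+\sigma^{-1}g_{ab}.
\]
So the inner product in \eqref{cross} is $O_\preceq\big(\sigma^4g_{ab}^2(m_{ab}+\sigma^{-1}g_{ab})\|u\|_a\|u\|_b\big)$. By \eqref{schur} and Schur's test, the terms with $a\neq b$ contribute $O_\preceq(\eta\sigma\|u\|^2)$ to \eqref{double}, which is $O_\preceq(\sigma\|f\|_+^2)$.
\end{proof}

The size of $Y$ is governed by the two quantities
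\[
\rho_B=h^d\sigma^2h^2\|B\Gh\Phi\J\|_\HS^2,\qquad\rho_\tot=h^d\sigma^2h^2\|\Gh\Phi\J\|_\HS^2 .
\]
One should think of $\rho_\tot$ as the density of the states accessible from $\Omega$, and of $\rho_B$ as the density of those among them that are seen by $B$. Let $\Pi=1_{[0,3]}(-h^2\Delta_g)$ and $\tau=1+h^d\tr(\Pi\im\Gh)$.

\begin{lem}\label{traces}
For every $\omega$ we have $\int_I\tau\,dE\leq C_*$. Moreover
\[
\rho_\tot\leq C_*\tau,\qquad\rho_B=h^d\tr\big(B(\im\Gh)B^*\big)+O(h\tau).
\]
\end{lem}

\begin{proof}
Write $\Gh^{-1}=-h^2\Delta_g-E-i\eta+A(E)$. The operators $1_aG_01_a$ continue holomorphically and boundedly to a fixed neighbourhood of the disc $|E-5/4|\leq1$. So $A(E)$ is holomorphic there, with $\|A\|=o(1)$, and $\im A\leq0$ for real $E$. By Cauchy's estimate, $\im\Gh^{-1}\leq-\eta-\frac12\im E$ on the upper half of the disc. For a unit vector $f$, the function $\im\langle\Gh f,f\rangle$ is therefore positive and harmonic on this half disc, and is at most $4$ at $5/4+i/2$. Harmonic measure from that point has density bounded below on $I$. Hence $\int_I\im\langle\Gh f,f\rangle\,dE\leq C_*$. Since $\Pi$ has rank at most $C_*h^{-d}$, the first claim follows.

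For $u=\Gh f$ we have $\|(1-\Pi)u\|\leq\|(-h^2\Delta_g-E)u\|\leq\|f\|+\frac12\|u\|$. Thus $\|\Gh f\|\leq2\|\Pi\Gh f\|+2\|f\|$. By the symmetry of $\Gh$ and $\Pi$, every Hilbert--Schmidt operator $K$ satisfies
\begin{equation}\label{uv}
\|K\Gh\|_\HS\leq2\|K\Gh\Pi\|_\HS+2\|K\|_\HS .
\end{equation}
Sum \eqref{ward} and \eqref{obs} over an orthonormal basis of the range of $\Pi$, and apply \eqref{uv} with $K=\sigma h\J\Phi^*$ and with $K=\eta^{1/2}B$. This gives
\[
h^d\|T\|_\HS^2\leq C_*\tau,\qquad h^d\eta\|B\Gh\|_\HS^2\leq Ch\tau .
\]
Taking transposes, $\rho_\tot=h^d\|T\|_\HS^2$, $\rho_B=h^d\|TB^{\mathsf T}\|_\HS^2$ and $\|\Gh B^{\mathsf T}\|_\HS=\|B\Gh\|_\HS$. The formula for $\rho_B$ now follows by summing \eqref{ward} over the image under $B^{\mathsf T}$ of an orthonormal basis.
\end{proof}

It remains to rule out the possibility that the waves leaving $R$ only ever visit a small set of scatterers, which sends them straight back. Let $\mathsf y_\pm$ be the average of $\|Y_a\|$ over the sites in $\Omega_\pm$, and let $\mathsf y=\max(\mathsf y_+,\mathsf y_-)$.

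\begin{prop}\label{mixing}
If $(E,\omega)$ is good, then
\[
\rho_B^2\leq\rho_\tot\,(C_*\mathsf y\rho_B+Ch)+Ch .
\]
\end{prop}

\begin{proof}
We write $\approx$ for equality up to $O(L^{-10})$ in norm. Put
\[
T_a=T\Phi_a,\qquad e_{ab}=\eta\,\Phi_a^*\Gh^*\Gh\Phi_b,\qquad e_a=e_{aa},\qquad Z_a=\eta\,\Phi_a^*\Gh^*B^*B\Gh\Phi_a .
\]
By \eqref{lawGh}, $\|\Phi_av\|_+\leq C|v|$. Polarising \eqref{ward} and Proposition \ref{kinetic}, and using \eqref{obs}, we get
\begin{equation}\label{chain}
T_a^*T_b\approx\Gamma_{ab}-e_{ab},\qquad Y_a\approx Z_a+T_a^*YT_a,\qquad\|Z_a\|\leq Ch^{-2k-8}L^{-1}.
\end{equation}
For a bounded block diagonal operator $X=(X_a)$, define $(\mathcal PX)_a=T_a^*XT_a$ and the positive functionals
\[
\mathfrak p(X)=h^d\sum_a\tr(\J X_a\J),\qquad\mathfrak k(X)=h^d\sum_a\tr(\J X_a\J\,\bar e_a),
\]
where the bar is entrywise conjugation. Then $\mathfrak p(Z)=\rho_B/L$ and $\mathfrak k(1)=\rho_\tot/L$.

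The $b$th block of $T_a$ is $T_{ba}=\sigma h\J\Phi_b^*\Gh\Phi_a$. Since $\Phi$ is real and $\Gh$ is symmetric,
\[
\sum_aT_{ba}\J^2T_{ba}^*=\J\,\overline{T_b^*T_b}\,\J\approx\J(1-\bar e_b)\J .
\]
Consequently
\begin{equation}\label{stationary}
\mathfrak p(\mathcal PX)\approx\mathfrak p(X)-\mathfrak k(X).
\end{equation}
Taking $X=Y$ and using \eqref{chain}, we find $\mathfrak p(Z)\approx\mathfrak k(Y)$. The Cauchy--Schwarz inequality for $\mathfrak k$ then gives
\begin{equation}\label{balance}
\rho_B^2\leq2\rho_\tot\,L\,\mathfrak k(Y^2)+Ch .
\end{equation}

To bound $\mathfrak k(Y^2)$, let $D_a=YT_a-T_aY_a$. Expanding and using \eqref{chain},
\[
D_a^*D_a\approx(\mathcal P(Y^2))_a-Y_a^2+Z_aY_a+Y_aZ_a-Y_ae_aY_a .
\]
We apply $\mathfrak p$ and use \eqref{stationary} with $X=Y^2$. This yields the energy identity
\begin{equation}\label{energy}
\mathcal D:=\mathfrak p\big((D_a^*D_a)_a\big)+\mathfrak p\big((Y_ae_aY_a)_a\big)+\mathfrak k(Y^2)\approx\mathfrak p(ZY+YZ),
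\end{equation}
in which all three terms of $\mathcal D$ are nonnegative.

We claim that $\mathcal D$ controls the variation of $\|Y_a\|$ from site to site. For $a\sim b$,
\[
Y_bT_b^*T_a-T_b^*T_aY_a=T_b^*D_a-D_b^*T_a .
\]
Also $\|Y_be_{ba}\|\leq2\|e_b^{1/2}Y_b\|$ and $\|e_{ba}Y_a\|\leq2\|e_a^{1/2}Y_a\|$. So by \eqref{chain},
\[
\|Y_b\Gamma_{ba}-\Gamma_{ba}Y_a\|\leq C\big(\|D_a\|+\|D_b\|+\|e_a^{1/2}Y_a\|+\|e_b^{1/2}Y_b\|+L^{-10}\big).
\]
Apply the matrix on the left to a top eigenvector of $Y_a$ and use \eqref{gram}. We see that $\|Y_a\|-\|Y_b\|$ is at most twice the right side, and the same holds with $a$ and $b$ exchanged. The sites in each box form a rectangular grid with $O(h^{-1})$ points on each side. The discrete Poincar\'e inequality therefore gives
\[
h^d\sum_{x_a\in\Omega_\pm}\big(\|Y_a\|-\mathsf y_\pm\big)^2\leq Ch^{-2}(\mathcal D+L^{-10}).
\]

The right side of \eqref{energy} is at most $C_*h^d\sum_a\|Y_a\|\|Z_a\|$. Writing $\|Y_a\|=\mathsf y_\pm+(\|Y_a\|-\mathsf y_\pm)$ and using the bound on $Z_a$ in \eqref{chain}, we obtain
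\[
\mathcal D\leq C_*\mathsf y\rho_BL^{-1}+Ch^{-2k-9}L^{-1}(\mathcal D+L^{-10})^{1/2}+CL^{-10}.
\]
As $h^{-4k-18}L^{-1}=h$, it follows that $L\mathcal D\leq C_*\mathsf y\rho_B+Ch$. Since $\mathfrak k(Y^2)\leq\mathcal D$, the proposition follows from \eqref{balance}.
\end{proof}

\section{Main Results}\label{sec:main}

For $w\in\mathcal X$, let $H=-h^2\Delta_{(1+w)g_0}$ and $\mathcal G=(H-E-i\eta)^{-1}$, acting on the $L^2$ space of $(1+w)g_0$. We study the time average of the observable $B^*B$,
\begin{equation}\label{Q}
Q_h(w)=h^d\int_0^\infty2\eta e^{-2\eta t}e^{itH}B^*Be^{-itH}\,dt=\frac{h^d\eta}{\pi}\int_\R\mathcal G^*B^*B\,\mathcal G\,dE .
\end{equation}
The two expressions agree by Plancherel's theorem. We have $0\leq Q_h\leq C_*h^d$ and $\tr Q_h=h^d\|B\|_\HS^2\leq C_*$. Fix a ball $X$ whose closure lies in $M'\setminus\overline{\mathcal Z}$.

\begin{prop}\label{flood}
There is $c_*>0$ with the following property. For every $w_0\in\mathcal X\cap C_c^\infty(\mathcal Z)$ there are $w_h\in\mathcal X$, converging to $w_0$ in $C^k$, such that $\tr(1_XQ_h(w_h))>c_*$ for all small $h$.
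\end{prop}

\begin{proof}
By Proposition \ref{density}, \eqref{lawB}, Lemma \ref{traces} and Markov's inequality, the good pairs $(E,\omega)$ with $\rho_B\geq c_*$ and $\rho_\tot\leq C_*$ have product measure at least $c_*$. For these pairs Proposition \ref{mixing} gives $\mathsf y\geq c_*$. Each box contains at least $c_*|\Omega|h^{-d}$ sites, and $\|\Phi\|\leq C_*$. Hence
\[
\E\int_Ih^d\eta\,\|BG1_\Omega\|_\HS^2\,dE\geq c_*|\Omega| .
\]
Choose values of $\omega$ and $\epsilon$ for which the integral is at least $c_*|\Omega|$. Put $w=w_\omega+w_\epsilon$ and $w_h=w_0+w$, so that $(1+w_h)g_0=(1+w)g$.

By \eqref{conformal}, $\mathcal G=(1+w)^{-\nu}G'(1+w)^{\nu+1}$, where $G'=(P+W-i\eta(1+w))^{-1}$. Since $G-G'=-i\eta G'wG$, we have $\|B(G-G')\|_\HS\leq\|w\|_{L^\infty}\|BG'\|_\HS$. Now $w\to0$ uniformly, $w$ vanishes on $\mathcal B$, and $\tr Q_h$ is bounded. We conclude that
\begin{equation}\label{box}
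\tr(1_\Omega Q_h(w_h))\geq c_*|\Omega|
\end{equation}
for small $h$.

The boxes depend on $w_0$, so we use ergodicity to transfer \eqref{box} to $X$. Along any subsequence we can pass to a further one on which $\tr(\Op_h(a)Q_h)\to\int a\,d\mathfrak m$ for all $a\in C_c^\infty(T^*M)$, where $\mathfrak m$ is a finite positive measure. No mass escapes to fibre infinity, because $\tr(HQ_hH)=h^d\|BH\|_\HS^2$ is bounded. Since $Q_h\leq C_*h^d$, the measure $\mathfrak m$ has bounded density with respect to $dx\,d\xi$. Next,
\[
i[H,Q_h]=2\eta(Q_h-h^dB^*B)
\]
is $o(h)$ in trace norm. The metrics converge to $g$ in $C^3$, so $\frac ih[H,\Op_h(a)]=\Op_h(\{|\xi|_g^2,a\})+o(1)$ on $L^2$. Thus $\mathfrak m$ is invariant under the geodesic flow of $g$.

By Proposition \ref{classical}, the density of $\mathfrak m$ is a function of $|\xi|_g$ almost everywhere on the cone over $U$. This cone contains almost every covector over $M\setminus\mathcal B$. So the projection of $\mathfrak m$ to $M\setminus\mathcal B$ is a constant multiple of the volume, and by \eqref{box} the constant is at least $c_*$. Hence $\liminf_{h\to0}\tr(1_XQ_h(w_h))\geq c_*|X|$.
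\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For fixed $h$, the function $w\mapsto\tr(1_XQ_h(w))$ is continuous on $\mathcal X$. Indeed, after identifying the $L^2$ spaces by multiplication by $(1+w)^{d/4}$, the group $e^{itH}$ is strongly continuous in $w$, and $B^*B$ is a fixed trace class operator. With $c_*$ as in Proposition \ref{flood}, the sets
\[
\{w\in\mathcal X:\tr(1_XQ_h(w))>c_*\text{ for some }h<1/j\},\qquad j\in\N,
\]
are therefore open and dense. By Baire's theorem their intersection is dense. Fix $w$ in it, and let $h$ run through a sequence tending to $0$ along which $\tr(1_XQ_h(w))>c_*$. Part (1) of the theorem holds for $(1+w)g_0$ by Proposition \ref{classical}.

Let $(u_j)$ be any orthonormal eigenbasis for this metric. By \eqref{Q}, each matrix element of $Q_h$ in this basis is the corresponding element of $h^dB^*B$ times a number of modulus at most $1$. The Cauchy--Schwarz inequality gives
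\[
c_*<h^d\sum_{j,l}|\langle B^*Bu_j,u_l\rangle|\,|\langle1_Xu_j,u_l\rangle|\leq Ch^d\sum_j\|Bu_j\|\,\|u_j\|_{L^2(X)} .
\]
By ellipticity and Weyl's law, the terms with $h^2E_j\notin I$ contribute $O(h^\infty)$. There are $O(h^{-d})$ other terms, and each factor in them is bounded. So at least $ch^{-d}$ indices $j$ satisfy
\begin{equation}\label{mixed}
h^2E_j\in I,\qquad\|Bu_j\|\geq c,\qquad\|u_j\|_{L^2(X)}\geq c,
\end{equation}
where $c>0$ does not depend on the basis.

Let $\mathcal N$ be the set of all $j$ that satisfy \eqref{mixed} for some $h$ in our sequence. By Weyl's law its upper density is bounded below. Let $K_U=S^*M|_{\overline X}\subset U$, and let $K_R\subset R$ be the radial projection of $\supp\mathfrak b$ to $S^*M$. If $\mu$ is associated to $\mathcal N$, we may pass to a subsequence on which $h^2E_j\to E\in I$. Then \eqref{mixed} gives
\[
\mu(K_U)\geq c^2,\qquad\int_{S^*M}|\mathfrak b(x,\sqrt E\xi)|^2\,d\mu\geq c^2 ,
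\]
and the second inequality bounds $\mu(K_R)$ from below. This proves part (2).

Finally, suppose that $\mathcal N_U$ and $\mathcal N_R$ were as in Conjecture \ref{percival}. Their union has density one, so one of them would contain infinitely many elements of $\mathcal N$. A semiclassical measure associated to those elements would vanish on $K_R$ or on $K_U$, contrary to part (2).
\end{proof}

\appendix
\section{}

Here we prove the counting estimate that was used to choose the torus. It is an averaged form of the Davenport--Heilbronn method. Recall that $q(m)=f_0^{-2}\sum\alpha_im_i^2$, and that $f_0$ does not depend on $\alpha$.

\begin{lem}\label{lattice}
Let $n\geq8$. For almost every $\alpha\in[1,2]^n$ and all sufficiently small $h\in2^{-\N}$, every interval $I'\subset[0,2]$ of length $\eta\in[h^{n/4},1]$ satisfies
\[
\#\{m\in\Z^n:h^2q(m)\in I'\}\leq C\eta h^{-n}.
\]
\end{lem}

\begin{proof}
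Let $\hbar=h/f_0$ and $\theta(t)=\sum_{m\in\Z}e^{-(1-it)\hbar^2m^2}$. Insert the weight $e^{-h^2q(m)}$ and majorise the indicator function of $I'$ by a Fej\'er kernel. The number to be estimated is then at most
\[
C\eta\int_{|t|\leq h^{-n/4}}\prod_{i=1}^n|\theta(\alpha_it)|\,dt .
\]
For $|t|\leq2/\hbar$, Poisson summation gives $|\theta(t)|\leq C\hbar^{-1}(1+|t|)^{-1/2}$. So the range $|t|\leq1/\hbar$ contributes $O(h^{-n})$ to the integral. For $|t|\geq1/\hbar$,
\[
\int_1^2|\theta(\alpha t)|^2\,d\alpha\leq\sum_{m,m'\in\Z}e^{-\hbar^2(m^2+m'^2)}\min\Big(1,\frac{2}{\hbar|m^2-m'^2|}\Big)\leq C\hbar^{-1}|\log\hbar|^2 .
\]
The mean over $\alpha\in[1,2]^n$ of the rest of the integral is therefore at most $Ch^{-3n/4}|\log h|^n\leq Ch^{1-n}$. By Markov's inequality and the Borel--Cantelli lemma, for almost every $\alpha$ this part is at most $h^{-n}$ for all small $h\in2^{-\N}$.
\end{proof}

\end{document}
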